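\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage[margin=1.4in]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Y}{\mathcal{Y}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\bydef}{\mathrel{\mathop{:}}=}
\newtheorem*{THM}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{Slanted Vector Fields for Arbitrary Fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An arbitrary projective family of varieties over $\P^m$ is pulled back by a generic
map of large degree $\P^b\dashrightarrow\P^m$. It is shown that the genus of every curve
in the pullback is bounded below linearly by its degree in the base, unless the curve
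lies in a locus covered by pseudosections, that is, by subfamilies with rationally
connected general fiber. No positivity is assumed on the fibers, and the required degree
depends only on the dimensions. This extends the converse to the Graber--Harris--Starr
theorem from sections to all multisections, and gives a height inequality for algebraic
points of unbounded degree over function fields. Over a non-isotrivial elliptic base one
gets a dichotomy: either the family has a section over some finite extension, or over
every finite extension only finitely many fibers have a rational point.

There are two ingredients: slanted vector fields having no pole in the direction of the
fibers, and a uniform gap for relative canonical classes over $\P^m$.

\medskip
\noindent\textit{Keywords:} Slanted vector fields, variational method, pseudosections,
algebraic hyperbolicity, heights over function fields.
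\end{abstract}
\subjclass[2020]{32Q45, 14G05, 14M22, 14E30}
\maketitle

\section*{Introduction}

The \textsl{variational method} studies a subvariety of a generic variety by letting it
move with the coefficients of the equations. Its output is a comparison between the
canonical class of the ambient variety and the pole order of a frame of \textsl{slanted
vector fields}, which move the point and the equations at the same time. It is therefore
normally applied to varieties of general type, whose canonical class can pay for the poles.

A fibration with, say, Calabi--Yau fibers has no such positivity along the fibers. One
may still ask for hyperbolicity \emph{relative to the base}: is the degree in the base of
a curve bounded by its genus, and do most fibers lack rational points? We answer this for
generic pullbacks of arbitrary families.

\subsubsection*{Pseudosections.}
Throughout, $k\subset\C$ is a countable algebraically closed field and
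\[
  \pi\colon\Y\to\P^m\qquad(m\geq1)
\]
is a morphism of projective $k$-schemes whose generic fiber is empty or has dimension at
most $r$. Following \cite{GHMS}, a \textsl{pseudosection} is an irreducible subvariety of
$\Y_\C$ dominating $\P^m$ whose geometric generic fiber is irreducible and birational to a
smooth rationally connected variety. A subvariety is \textsl{covered by pseudosections} if
its general point lies on a pseudosection contained in it.

By the theorem of Graber, Harris and Starr \cite{GHS}, a pseudosection yields a section
over every curve through a general point of $\P^m$. It is thus an obstruction to any
relative hyperbolicity. We show that it is the only one.

\subsubsection*{Generic pullbacks.}
Fix $b,d\geq1$. Let $V$ be the space of $(m+1)$-tuples of forms of degree $d$ in the
variables $X_0,\dotsc,X_b$, and put $N\bydef\dim V$. A point $\varphi$ of the space of
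lines $\P(V)$ is a rational map $\P^b\dashrightarrow\P^m$. We study the pullback
\[
  X_\varphi\bydef\bigl\{(x,y)\in\P^b\times\Y\colon\varphi(x)=\pi(y)\bigr\},
\]
taken over the domain of $\varphi$.

In order to treat constant and moving coefficients together, we consider a smooth
connected complex projective variety $T$ with three morphisms
\begin{equation}\label{eq:data}
  \varphi\colon T\to\P(V),\qquad x\colon T\to\P^b,\qquad y\colon T\to\Y,
  \qquad\text{such that}\quad\pi\circ y=\varphi(x).
\end{equation}
It is understood that the tuple $\varphi(x)$ does not vanish identically. We write
$\Lambda\bydef\varphi^\star\O(1)$ and $\Xi\bydef x^\star\O(1)$. A morphism from $T$ to a
$k$-variety is termed \textsl{generic} if its image lies in no proper closed subset defined
over $k$. For instance, a very general constant $\varphi$ is generic.

\begin{THM}
There is a constant $\delta=\delta(m,r)\in(0,1]$, equal to $1$ for $r\leq1$, with the
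following property. Put
\[
  \varepsilon\bydef\delta\,d-(2b+r+1).
\]
In \eqref{eq:data}, suppose that $\varphi$ is generic, and that the smallest
$k$-subvariety of $\Y$ containing $y(T)$ is not covered by pseudosections. Then:
\begin{itemize}
\item{\normalfont(\textsl{Curves})} If $T$ is a curve of genus $g$, then
\[
  \varepsilon\,\deg\Xi\;\leq\;\max(2g-2,0)+N\deg\Lambda .
\]
\item{\normalfont(\textsl{Any dimension})} If $T$ is not uniruled, then
$K_T+N\Lambda-\varepsilon\,\Xi$ is pseudo-effective.
\end{itemize}
\end{THM}

The second hypothesis is automatic when $\pi$ has no pseudosection. Notice that neither
the degree of $\Y$ nor the degree of $y$ appears in the statement. In \S3 we draw the
following consequences, for $\varepsilon>0$.
\begin{itemize}
\item If $\pi$ has no pseudosection, every multisection of degree $h$ over a very general
rational curve of degree $d$ has $2g-2\geq\varepsilon h$.
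\item A very general hypersurface of bidegree $(d,e)$ in $\P^b\times\P^n$, with $b\leq n$,
satisfies such a bound as soon as $e\geq n+1$. This condition on $e$ is optimal.
\item Over a non-isotrivial elliptic curve, a generic pullback either acquires a section
over a finite extension, or has only finitely many fibers with a rational point over each
finite extension.
\end{itemize}

\subsubsection*{State of the art.}
The variational method is due to Clemens, Ein and Voisin \cite{Cle,Ein,Voi}, and our
inequality is modeled on their genus bounds. Siu \cite{Siu} carried the method to jet
spaces, where frames of low pole order were built by Merker \cite{Mer} and Darondeau
\cite{Dar}. The two families of vector fields of \S2 are the order zero members of these
constructions. Mourougane \cite{Mou} used the method for sections of moving families of
hypersurfaces of large degree, and Yeong \cite{Yeo} studied the algebraic hyperbolicity of
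hypersurfaces in products of projective spaces.

For arbitrary fibers, the closest result is that of Graber, Harris, Mazur and Starr
\cite{GHMS}: a family having a \emph{section} over a very general, sufficiently positive
curve has a pseudosection. They work over any base, by degeneration. Over $\P^m$, the Main
Theorem reaches the same conclusion from any multisection whose genus is small compared
with its degree. For very general elliptic surfaces, the absence of unexpected rational
curves is a theorem of Ulmer \cite{Ulm}.

Varieties of general type have seen decisive progress very recently: a proof of Vojta's
conjecture has been announced \cite{OAI}, and the Green--Griffiths--Lang conjecture has been
established for surfaces \cite{GHX}. We use neither. Vojta's inequality does not give our
statement, because its error term is a small multiple of an \emph{ample} height on the
total space. When the canonical class comes from the base, it only says that the height in
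the base is small compared with the height in the fiber, and the latter is not bounded.

The first half of the proof of our gap (Proposition~\ref{prop:gap}) follows the known
approach to Fujita's spectrum conjecture through Mori fiber spaces; see \cite{HL}.

\subsubsection*{Organization of the paper.}
In \S1 we show that the relative canonical class of a family of non-uniruled varieties over
$\P^m$ dominates a fixed multiple of the hyperplane class, unless the family is covered by
sections. In \S2 we construct the slanted vector fields and deduce an upper bound for the
same class. In \S3 we compare the two bounds and give the applications.

\section{A Gap for the Relative Canonical Class}

In this section the ground field is $\C$. For a variety mapping to a projective space, $H$
denotes the pullback of the hyperplane class. We write $A\preceq B$ when $B-A$ is
pseudo-effective. A point is considered as non-uniruled.

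\subsubsection*{Standard material.}
We use the following published results. Varieties are projective.

\smallskip
\noindent(F1) \cite{BDPP,CP}. If $T$ is smooth and not uniruled, then $K_T\succeq0$, and
every coherent subsheaf $\mathcal N$ of the tangent bundle has $c_1(\mathcal N)\preceq0$.

\smallskip
\noindent(F2) \cite{BP}, combined with (F1). Let $Y\to S$ be a surjective morphism of smooth
varieties, such that the components of the general fiber are not uniruled. Then
$K_{Y/S}\succeq0$. (Disconnected fibers are handled by Stein factorization and the
ramification formula.)

\smallskip
\noindent(F3) \cite{Kol1,Kol2}. Let $f\colon Y\to\P^m$ be surjective, with $Y$ smooth. Then
$H^i(\P^m,f_\star\omega_Y(j))=0$ for $i,j\geq1$, and $H^m(\P^m,f_\star\omega_Y)$ is a direct
summand of $H^m(Y,\omega_Y)$.

\smallskip
\noindent(F4) \cite[Cor.~1.3.3]{BCHM}. If $(W,\Delta)$ is a $\Q$-factorial klt pair and
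$K_W+\Delta$ is not pseudo-effective, some $(K_W+\Delta)$-minimal model program ends with a
Mori fiber space.

\smallskip
\noindent(F5) \cite{Bir2}, and \cite{Bir1} for the Cartier index. For every $n$ there are
positive integers $I$ and $M$ such that, for any Fano variety $F$ of dimension at most $n$
with log discrepancies at least $1/2$, the divisor $IK_F$ is Cartier and
$(-IK_F)^{\dim F}\leq M$.

\subsubsection*{Fibers with a canonical form.}

\begin{lemma}\label{lem:kollar}
Let $f\colon Y\to\P^m$ be a surjective morphism from a smooth projective variety. Suppose
that $H^i(Y,\O_Y)=0$ for $i>0$ and that $f_\star\omega_Y\neq0$. Then either $f$ is
birational, or $K_Y+mH$ has a nonzero section.
\end{lemma}

\begin{proof}
If $\dim Y>m$, put $\mathcal G\bydef f_\star\omega_Y$. By Serre duality
$H^m(Y,\omega_Y)=0$, whence $H^m(\P^m,\mathcal G)=0$ by (F3).

If $\dim Y=m$, the trace gives $f_\star\omega_Y=\omega_{\P^m}\oplus\mathcal G$, where
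$\mathcal G\neq0$ unless $f$ is birational. Both $H^m(Y,\omega_Y)$ and
$H^m(\P^m,\omega_{\P^m})$ have dimension one, so again $H^m(\P^m,\mathcal G)=0$.

Together with the vanishing in (F3), this gives $H^i(\P^m,\mathcal G(m-i))=0$ for all
$i\geq1$. By Castelnuovo--Mumford regularity, $\mathcal G(m)$ is globally generated.
\end{proof}

\begin{lemma}\label{lem:exc}
Let $\mu\colon Y\to F$ be a resolution of a normal projective variety. A $\mu$-exceptional
divisor $G$ that is pseudo-effective is effective.
\end{lemma}

\begin{proof}
Write $G=G_+-G_-$, with $G_\pm$ effective and without common component, and let $A$ be ample
on $F$. For each $j\geq1$ the divisor $\mu^\star A+jG$ is big, so there are an integer
$l\geq1$ and a rational function $u$ with $\operatorname{div}u+l\mu^\star A+ljG\geq0$.
Pushing forward to $F$ and pulling back, one gets $\operatorname{div}u+l\mu^\star A\geq0$.
Comparing along the components of $G_-$, this effective divisor is at least $ljG_-$. Hence
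$jG_-\preceq\mu^\star A$ for all $j$, which forces $G_-=0$.
\end{proof}

\subsubsection*{General case.}
A non-uniruled fiber need not carry a canonical form. We reduce to Lemma~\ref{lem:kollar} by
passing to a Fano subfamily, and then to a cyclic cover of it.

\begin{proposition}\label{prop:gap}
There is $\delta=\delta(m,r)\in(0,1]$, equal to $1$ for $r\leq1$, with the following
property. Let $W\to\P^m$ be a surjective morphism from a smooth projective variety of
dimension at most $m+r$, such that the components of the general fiber are not uniruled.
Then either
\[
  K_W+(m+1-\delta)H\succeq0,
\]
or a general point of $W$ lies on a subvariety that maps birationally onto $\P^m$.
\end{proposition}

\begin{proof}
Take $I$ and $M$ from (F5) for $n=m+r$. Set $\delta\bydef1/M$ if $r\geq2$ and
$\delta\bydef1$ if $r\leq1$. Put $t\bydef m+1-\delta\geq1$, and assume that $K_W+tH$ is not
pseudo-effective.

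\smallskip
\textit{a. A Fano subfamily.}
Choose an integer $q\geq2t$ and a general, hence smooth, divisor $D\in|qH|$. The pair
$(W,\frac tqD)$ has log discrepancies at least $1/2$. By (F4), a minimal model program for
this pair gives a birational contraction $W\dashrightarrow W'$ and a Mori fiber space
$W'\to Z$. Log discrepancies do not decrease along the program, and $W'$ is
$\Q$-factorial. So a general fiber $F$ of $W'\to Z$ has log discrepancies at least $1/2$.

Let $H_F$ be the restriction to $F$ of the pushforward of $H$. It is the class of an
effective integral Weil divisor, and it is $\Q$-Cartier. The divisor $-(K_F+tH_F)$ is
ample. As the relative Picard number is one, $H_F$ is numerically trivial or ample. In both
cases $F$ is Fano.

Let $\widehat W$ be a common resolution of $W$ and $W'$, and let $Y$ be the fiber of
$\widehat W\to Z$ lying over $F$. Then $Y\to F$ is a resolution, $Y$ maps to $\P^m$, and the
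pushforward of $H$ from $Y$ to $F$ is $H_F$. The images in $W$ of the varieties $Y$ pass
through a general point. It is therefore enough to show that $Y\to\P^m$ is birational.

\smallskip
\textit{b. The Fano index.}
Let $s$ be the dimension of the image of $Y$ in $\P^m$. The components of the general
fibers of $Y$ over this image are not uniruled. Indeed, they are the components of the
general fibers of the morphism to $Z$, restricted to a general fiber of
$\widehat W\to\P^m$, and the latter has no uniruled component. Compose with a finite linear
projection of the image onto $\P^s$ and apply (F2):
\begin{equation}\label{eq:psefY}
  K_Y+(s+1)H\succeq0 .
\end{equation}
Pushing forward gives $K_F+(s+1)H_F\succeq0$. Hence $H_F$ is ample, and
\[
  -K_F\equiv\tau H_F\qquad\text{with}\qquad m\leq t<\tau\leq s+1\leq m+1 .
\]
In particular $s=m$. Since $F$ is klt and Fano, it has rational singularities and
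$H^i(Y,\O_Y)=0$ for $i>0$.

Suppose that $r\leq1$. The general fiber of $f\colon Y\to\P^m$ consists of points or of
curves of positive genus, so $f_\star\omega_Y\neq0$. The divisor $K_Y+mH$ has no section,
because its pushforward is numerically $(m-\tau)H_F$. By Lemma~\ref{lem:kollar}, $f$ is
birational, and we are done.

Suppose from now on that $r\geq2$. The number
$\beta\bydef H_F\cdot(-IK_F)^{\dim F-1}$ is a positive integer, and
\[
  \tau\,I\beta=(-IK_F)^{\dim F}\leq M .
\]
As $\tau>1$, the number $\tau$ is a fraction with denominator $I\beta<M$. It lies in the
interval $(m+1-1/M,\,m+1]$. Hence $\tau=m+1$.

\smallskip
\textit{c. The extremal case.}
The Weil divisor $K_F+(m+1)H_F$ is numerically trivial on a klt Fano variety, so it is
torsion. Let $F'\to F$ be the associated connected cyclic cover. It is \'etale in
codimension one, so $F'$ is again klt and Fano, and the pullback of $K_F+(m+1)H_F$ is
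principal.

Choose a resolution $\mu\colon Y'\to F'$ that dominates $Y$, and let $f\colon Y'\to\P^m$ be
the induced morphism. The divisor $K_{Y'}+(m+1)H$ is linearly equivalent to a
$\mu$-exceptional divisor. It is pseudo-effective, by \eqref{eq:psefY} and the ramification
formula for $Y'\to Y$. By Lemma~\ref{lem:exc} it has a nonzero section, so
$f_\star\omega_{Y'}\neq0$.

On the other hand $H^i(Y',\O_{Y'})=0$ for $i>0$. Moreover $K_{Y'}+mH$ has no section, since
its pushforward to $F'$ is anti-ample. By Lemma~\ref{lem:kollar}, $f$ is birational. So is
$Y\to\P^m$, through which $f$ factors.
\end{proof}

\section{Construction of Slanted Vector Fields}

In this section $\varphi$ and $x$ are as in \eqref{eq:data}, and the rational map
$\varphi(x)\colon T\dashrightarrow\P^m$ extends to a morphism. The $m+1$ sections
$\varphi(x)$ of $\Lambda+d\,\Xi$ then vanish together exactly along an effective divisor
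$E$, and on $T$
\begin{equation}\label{eq:H}
  H=\Lambda+d\,\Xi-E .
\end{equation}

\subsubsection*{Algebraic equations of the tangent space.}
We look for vector fields on $\P(V)\times\P^b$ that are tangent to the fibers of the
evaluation map
\[
  \operatorname{ev}\colon\P(V)\times\P^b\dashrightarrow\P^m .
\]
They leave the point of $\P^m$ fixed, which is why they will cost nothing along the fibers
of $\pi$.

Let $U\bydef k^{b+1}$. By the Euler sequences, the pullback to $T$ of the tangent bundle of
$\P(V)\times\P^b$ is
\[
  \mathcal E=\frac{V\otimes\Lambda}{\O\cdot\varphi}\oplus\frac{U\otimes\Xi}{\O\cdot x},
  \qquad
  c_1(\mathcal E)=N\Lambda+(b+1)\,\Xi .
\]
Consider the surjective map of vector bundles
\[
  \mathsf D\colon(V\otimes\Lambda)\oplus(U\otimes\Xi)\to(\Lambda\otimes\Xi^d)^{\oplus(m+1)},
  \qquad
  (\psi,u)\mapsto\psi(x)+\sum_iu_i\,\partial_i\varphi(x).
\]
The section $\varphi(x)$ of the target spans a line subbundle $\O(E)$. Let $\mathcal Q$ be
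the quotient by this subbundle. Since $\mathsf D(\varphi,0)=\varphi(x)$ and
$\mathsf D(0,x)=d\,\varphi(x)$, the map $\mathsf D$ induces a surjection
$\mathcal E\to\mathcal Q$. Outside $E$, this surjection is the differential of
$\operatorname{ev}$.

Let $\mathcal K$ be its kernel. By \eqref{eq:H}, $c_1(\mathcal Q)=(m+1)H+mE$. Thus
\begin{equation}\label{eq:K}
  \operatorname{rank}\mathcal K=N-1+b-m,
  \qquad
  c_1(\mathcal K)=N\Lambda+(b+1)\,\Xi-(m+1)H-mE .
\end{equation}

\subsubsection*{Generators of pole order one.}

\begin{lemma}\label{lem:fields}
The bundle $\mathcal K\otimes\Xi$ is generated by its global sections at the generic point
of $T$. Consequently, every coherent quotient of $\mathcal K$ of rank $j$ has first Chern
class $\succeq-j\,\Xi$.
\end{lemma}

\begin{proof}
We exhibit two families of elements of $\ker\mathsf D$.

For a linear map $\alpha\colon U\to U$, the pair
\[
  \mathsf V_\alpha\bydef\Bigl(-\sum_i(\alpha X)_i\,\partial_i\varphi(X),\ \alpha x\Bigr)
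\]
is a global section of $\ker\mathsf D$. The second components of these sections span
$U\otimes\Xi$ at every point.

Next, let $G$ be a tuple of forms of degree $d-1$ with coefficients in $k$, and let $\sigma$
be a section of $\Lambda$. The pair
\[
  \mathsf U_{i,j,G,\sigma}\bydef\bigl(\sigma\,(x_jX_i-x_iX_j)\,G(X),\ 0\bigr)
\]
is a global section of $\ker\mathsf D\otimes\Xi$. The linear forms $x_jX_i-x_iX_j$ generate
the ideal of the point $x$, and $\Lambda$ is globally generated. So these sections span, at
every point, all pairs $(\psi,0)$ with $\psi(x)=0$.

As $\Xi$ is globally generated, it follows that $\ker\mathsf D\otimes\Xi$ is globally
generated. Outside $E$, the map $\ker\mathsf D\to\mathcal K$ is onto: if
$\mathsf D(\psi,u)=c\,\varphi(x)$, then $(\psi-c\varphi,u)$ lies in $\ker\mathsf D$ and has
the same class in $\mathcal E$. This proves the first assertion.

For the second, the torsion of a quotient has an effective first Chern class. The
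determinant of its torsion-free part, twisted by $j\,\Xi$, has a nonzero section.
\end{proof}

\subsubsection{Upper bound for the relative canonical class.}

\begin{proposition}\label{prop:key}
Let $W$ be a smooth projective $k$-variety of dimension $w$, with a $k$-morphism to $\P^m$
that need not be surjective. Let $y\colon T\to W$ be a lift of $\varphi(x)$. Suppose that
$\varphi$ and $y$ are generic and that $T$ is not uniruled. Then
\[
  y^\star\bigl(K_W+(m+1)H\bigr)+mE\;\preceq\;K_T+N\Lambda+(2b+1+w-m)\,\Xi .
\]
\end{proposition}

\begin{proof}
The data are defined over a finitely generated extension of $k$ inside $\C$. So there are a
smooth $k$-variety $Z$ with $k(Z)\subset\C$ and a smooth projective family $\mathcal C\to Z$
whose base change to $\C$ is $T$, such that $\varphi$, $x$ and $y$ extend to $k$-morphisms
on $\mathcal C$. Let $\mathcal T$ be the pullback to $T$ of the tangent bundle of
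$\mathcal C$ over $k$. It is an extension of a trivial bundle by the tangent bundle of $T$.
Hence $c_1(\mathcal T)=-K_T$ and, by (F1),
\begin{equation}\label{eq:sub}
  c_1(\mathcal N)\preceq0\qquad\text{for every coherent subsheaf }\mathcal N\subset\mathcal T .
\end{equation}

Genericity means that $\varphi$ and $y$ are dominant on $\mathcal C$. The generic point of
$T$ maps to that of $\mathcal C$, and the characteristic is zero. So the differentials
$d\varphi$ and $dy$, viewed as maps on $\mathcal T$, have generic ranks $N-1$ and $w$.

Let $\mathcal F\subset\mathcal T$ be the kernel of $dy$. The quotient
$\mathcal T/\mathcal F$ is a subsheaf of full rank of $y^\star T_W$, whence
\begin{equation}\label{eq:one}
  y^\star K_W\preceq K_T+c_1(\mathcal F).
\end{equation}

Put $\rho\bydef(d\varphi,dx)\colon\mathcal T\to\mathcal E$. Outside $E$, the composite
$\mathcal T\to\mathcal E\to\mathcal Q$ is the differential of $\varphi(x)$. This map factors
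through $y$, so the composite kills $\mathcal F$. As $\mathcal Q$ is locally free,
$\rho(\mathcal F)\subset\mathcal K$.

Now $\rho$ has rank at least $N-1$, and $\mathcal F$ has corank $w$ in $\mathcal T$. So
$\rho(\mathcal F)$ has rank at least $N-1-w$. By \eqref{eq:K}, the quotient
$\mathcal K/\rho(\mathcal F)$ has rank at most $b+w-m$. Applying \eqref{eq:sub} to
$\mathcal F\cap\ker\rho$, and Lemma~\ref{lem:fields} to this quotient, we get
\begin{equation}\label{eq:two}
  c_1(\mathcal F)\preceq c_1\bigl(\rho(\mathcal F)\bigr)
  \preceq c_1(\mathcal K)+(b+w-m)\,\Xi .
\end{equation}
It remains to combine \eqref{eq:one}, \eqref{eq:two} and \eqref{eq:K}.
\end{proof}

\subsubsection*{Fundamental case.}
Take for $W$ a hyperplane of $\P^m$, for $\varphi$ a constant, and for $T$ a curve. Then $x$
is a curve on a very general hypersurface of degree $d$ in $\P^b$, and the proposition gives
$(d-2b)\deg\Xi\leq2g-2$. Up to a unit in the coefficient, this is the bound of Clemens. What
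matters for us is that the right-hand side in Proposition~\ref{prop:key} involves $W$ only
through its dimension. We may therefore choose $W$ \emph{after} the curve.

\section{Genera and Heights on Generic Pullbacks}

\subsubsection*{Proof of the Main Theorem.}
Take $\delta$ from Proposition~\ref{prop:gap}, and assume first that $T$ is not uniruled.
Let $W_0\subset\Y$ be the smallest $k$-subvariety containing $y(T)$. We claim that there are
a smooth projective $k$-variety $W$ over $\P^m$ and a dominant rational map
$W_0\dashrightarrow W$ over $\P^m$, such that
\begin{equation}\label{eq:claim}
  \dim W\leq m+r,\qquad K_W+(m+1-\delta)H\succeq0 .
\end{equation}

If $W_0$ does not dominate $\P^m$, let $W$ be a resolution of $\pi(W_0)$, of dimension
$w\leq m-1$. The ramification formula for a finite linear projection to $\P^w$ gives
$K_W+(w+1)H\succeq0$. Since $w+1\leq m+1-\delta$, we get \eqref{eq:claim}.

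If $W_0$ dominates $\P^m$, let $W$ be a smooth projective model of its relative maximal
rationally connected quotient. It is obtained from the maximal rationally connected
fibration of a smooth model of the generic fiber, over the algebraic closure of $k(\P^m)$ in
$k(W_0)$; see \cite[IV.5]{KolB}. There is then a resolution of $W_0$ with a morphism $q$ to
$W$ whose general fiber is rationally connected. By \cite{GHS}, the components of the
general fiber of $W\to\P^m$ are not uniruled. Clearly $\dim W\leq m+r$.

Suppose that a general point of $W_\C$ lies on a subvariety mapping birationally onto
$\P^m$. The main components of the preimages under $q$ of these subvarieties then give
pseudosections covering $W_0$, against our hypothesis. So Proposition~\ref{prop:gap} gives
\eqref{eq:claim}, and the claim is proved.

Since $y$ is generic in $W_0$, it induces a generic rational map from $T$ to $W$. The
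assertion to be proved descends by pushforward from any smooth blowup of $T$. So we may
assume that this map is a morphism, still denoted by $y$.

A pseudo-effective class defined over $k$ is a limit of effective $\Q$-divisors defined over
$k$, and none of them contains $y(T)$. Thus \eqref{eq:claim} pulls back to $T$. Using
$\delta\leq m$, then \eqref{eq:H} and Proposition~\ref{prop:key}, we obtain
\[
  \delta(\Lambda+d\,\Xi)
  \;\preceq\;\delta H+mE
  \;\preceq\;y^\star\bigl(K_W+(m+1)H\bigr)+mE
  \;\preceq\;K_T+N\Lambda+(2b+r+1)\,\Xi .
\]
This proves the second statement, and the first one for $g\geq1$. For $g=0$, compose the
three maps with a double cover of $T$ by an elliptic curve, and divide the resulting
inequality by two.\qed

\subsubsection*{Very general pullbacks.}
Taking $\varphi$ constant gives the following at once.

\begin{corollary}\label{cor:const}
Suppose that $\pi$ has no pseudosection, that $b\leq m$ and that $\varepsilon>0$. Let
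$\varphi\colon\P^b\to\P^m$ be very general of degree $d$. Then every rational or elliptic
curve of $X_\varphi$ is contracted in $\P^b$. Every other curve, of geometric genus $g$ and
of degree $h$ with respect to $\O_{\P^b}(1)$, satisfies $2g-2\geq\varepsilon h$. More
generally, $K_T-\varepsilon\,\Xi$ is pseudo-effective on any resolution $T$ of a
non-uniruled subvariety of $X_\varphi$.
\end{corollary}

For surjective $\pi$, the growth in $d$ is the right one. Indeed, fix a subvariety of $\Y$
that is generically finite over $\P^m$, with branch divisor of degree $\beta$. By the
Hurwitz formula, the curves that it cuts out over a general line of $\P^b$ have
$2g-2\leq\beta dh$.

\subsubsection*{Hypersurfaces in products.}
Let $\Y\to\P^m=|\O_{\P^n}(e)|$ be the universal hypersurface of degree $e$ in $\P^n$, so
that $r=n-1$ and $k=\overline{\Q}$. The varieties $X_\varphi$ are then the hypersurfaces of
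bidegree $(d,e)$ in $\P^b\times\P^n$.

\begin{lemma}\label{lem:nops}
For $e\geq n+1$, the universal hypersurface has no pseudosection.
\end{lemma}

\begin{proof}
Suppose that it has one. For a general form $G$ of degree $e$, the curve of equations
\[
  F_s\bydef z_0^e+s\,z_1^e+\dotsb+s^nz_n^e+s^{n+1}G(z)\qquad(s\in\C)
\]
passes through a general point of $\P^m$. By \cite{GHS}, the equation $F_s(z)=0$ has a
solution $z\in\C[s]^{n+1}$ with $z(0)\neq0$. Let $i$ be the least index with $z_i(0)\neq0$.
The term $s^iz_i^e$ has order $i$ at $s=0$. All the other terms have larger order, since
$e\geq n+1>i$. This is absurd.
\end{proof}

\begin{corollary}\label{cor:hyp}
Let $b\leq n$, $e\geq n+1$ and $\delta d>2b+n$. On a very general hypersurface of bidegree
$(d,e)$ in $\P^b\times\P^n$, every curve of degree $h>0$ with respect to $\O_{\P^b}(1)$ has
\[
  2g-2\geq(\delta d-2b-n)\,h .
\]
\end{corollary}

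For $e\leq n$ the conclusion fails for every $d$, since Tsen's theorem provides sections
over the lines of $\P^b$. For $e=n+1$ the fibers are Calabi--Yau.

\subsubsection*{Rational points.}
A point of $\P(V)$ over a field containing $k$ is termed generic if the ratios of its
coordinates are algebraically independent over $k$. Over the function field of a complex
curve, this agrees with the previous definition.

Let $K$ be such a function field, and let $L=\C(T)$ be a finite extension, where $T$ has
genus $g$. We normalize heights by $[L:K]$, and put
$\operatorname{disc}(L)\bydef\max(2g-2,0)/[L:K]$. The first statement of the Main Theorem
then reads as follows.

\begin{corollary}\label{cor:height}
Suppose that $\pi$ has no pseudosection, that $b\leq m$ and that $\varepsilon>0$. Let
$\varphi\in\P(V)(K)$ be generic. For every finite extension $L/K$ and every point
$(x,y)\in X_\varphi(L)$,
\[
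  \varepsilon\,h(x)\leq\operatorname{disc}(L)+N\,h(\varphi).
\]
\end{corollary}

There is no exceptional set, and the constants do not depend on $L$. On a base with the
Northcott property, the bound becomes a finiteness statement.

\begin{corollary}\label{cor:dich}
Let $K$ be either the function field of a complex curve, or a finitely generated extension
of $k$. Let $A/K$ be an elliptic curve whose $j$-invariant is not in $\C$, respectively not
in $k$, and let $\psi\colon A\to\P^1$ be a nonconstant $K$-morphism. Take $b=1$, $\delta d>r+3$
and a generic $\varphi\in\P(V)(K)$. Let $X\to A$ be the pullback of $\pi$ by
$\varphi\circ\psi$.
\begin{itemize}
\item If $\pi$ has a pseudosection, then $X\to A$ has a section over a finite extension of
$K$.
\item If not, then for every finite extension $L/K$ the image of $X(L)$ in $A(L)$ is finite.
\end{itemize}
\end{corollary}

\begin{proof}
If $\pi$ has a pseudosection, it has one defined over $k$. This follows by spreading out and
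specializing, because rational connectedness is preserved in smooth families. As $\varphi$
is generic, $\varphi\circ\psi$ sends the generic point of $A$ to the generic point of
$\P^m_k$. The pullback of the pseudosection therefore has rationally connected geometric
generic fiber over $A$, and \cite{GHS}, applied over $\overline K$, gives a section.

Suppose that there is no pseudosection. In the function field case,
Corollary~\ref{cor:height} bounds $h(\psi(P))$ for all $P$ in the image of $X(L)$. A
non-isotrivial elliptic curve has only finitely many $L$-points of bounded height
\cite[III.5]{Sil}.

In the finitely generated case, choose a transcendence basis $j,s_2,\dotsc,s_l$ of $L/k$
beginning with the $j$-invariant, and embed $k(s_2,\dotsc,s_l)$ in $\C$ over $k$. Then $L$
embeds over $k$ in a finite extension of $\C(j)$. The curve $A$ is non-isotrivial there and
$\varphi$ is still generic, so the previous case applies.
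\end{proof}

As an illustration, apply this to the universal hypersurface of degree $n+1$ in $\P^n$,
with $n\geq2$. Take $A$ and $\psi$ defined over $k(j)$, and $\varphi$ generic over $k(j)$.
The hypersurface $X_\varphi$ is smooth, and so are its fibers over the branch points of
$\psi$. Hence $X$ is smooth. All the fibers of $X\to A$ are reduced, because non-reduced
forms have codimension at least two.

The variety $X$ is then special in the sense of Campana \cite{Cam}. Indeed, the general
fiber has trivial canonical bundle and is special, so a fibration of general type on $X$
would have to be $X\to A$ itself. But the orbifold base of the latter is an elliptic curve
with empty boundary. Nevertheless, by Lemma~\ref{lem:nops} and Corollary~\ref{cor:dich},
$X(L)$ lies in finitely many fibers for every finite extension $L/K$. Thus, over these
fields, special varieties fibered in Calabi--Yau hypersurfaces of any positive dimension can
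fail to have potentially dense rational points.

\subsubsection*{Limits of the method.}
For $r\geq2$ the constant $\delta$ comes from (F5), and we have no explicit value for it.
Over the base $\P^b$ itself, we prove that the fibers with a rational point have bounded
height, but not that they are finite in number. Finally, the argument differentiates the
coefficients of $\varphi$. It says nothing about number fields, nor about entire curves.

\end{document}
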